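\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Lie}{\mathcal L}
\newcommand{\calS}{\mathcal S}
\newcommand{\calF}{\mathcal F}
\newcommand{\calE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\bz}{\mathbf z}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
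\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Einstein metrics on connected sums of projective planes]
{Einstein metrics on connected sums\\ of complex projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{53C25 (Primary); 53C21, 57K40 (Secondary)}
\keywords{Einstein metric, signature, Dehn filling, gravitational instanton}

\begin{abstract}
We show that the connected sum $p\,\CP\#q\,\CPb$, with its standard
smooth structure, carries an Einstein metric whenever $5\le q<p\le 2q$.
The metrics satisfy $\Ric=-3g$, and their volumes can be taken
arbitrarily close to $8\pi^2/3$, whatever the values of $p$ and $q$.
Thus the volume of a closed, simply connected Einstein four-manifold
with $\Ric=-3g$ bounds neither its Euler characteristic nor its
signature.

The metrics are obtained by placing rings of Chen--Teo and Kerr
instantons in Dehn fillings of a hyperbolic link complement.
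\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric $g$ is Einstein if $\Ric(g)=\lambda g$ for a
constant $\lambda$. On a closed oriented four-manifold, such a metric
forces the Hitchin--Thorpe inequality $2\chi\ge 3|\sign|$ between the
Euler characteristic and the signature. The simplest manifolds on which
to test the converse are the connected sums
\[
  M_{p,q}=p\,\CP\,\#\,q\,\CPb,\qquad p\ge q,
\]
for which the inequality reads $p\le 5q+4$.

The classical Einstein metrics on these manifolds\footnote{Earlier work
is described, with references, in Section \ref{sec-history}.} are
conformal to K\"ahler metrics, and all have $q\le1$. For $q\ge2$,
Seiberg--Witten theory shows that $M_{p,q}$ has no symplectic structure
with either orientation, so K\"ahler geometry gives no examples. We are
concerned with the following two questions.

\begin{itemize}
\item Which of the manifolds $M_{p,q}$ admit Einstein metrics? This is a
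basic case of the existence problem discussed in \cite{Besse}.

\item If $\Ric=-3g$, does the volume control the characteristic numbers?
The Gauss--Bonnet formula bounds the volume in terms of $\chi$. There is
a bound in the opposite direction for hyperbolic metrics, and also for
K\"ahler--Einstein metrics, by Noether's inequality.
\end{itemize}

The aim of this paper is to settle the first question in the whole
sector $5\le q<p\le 2q$, and to answer the second in the negative. On
each manifold in this sector we construct metrics with $\Ric=-3g$ and
with volume as close as we wish to $8\pi^2/3$. The precise statement is
Theorem \ref{thm-main}.

We start from a hyperbolic manifold of volume $8\pi^2/3$ which is the
complement of five tori in $S^4$, and we close each cusp along a curve
of length about $N$. For a suitable choice of the curve, the core of the
filling is a flat two-torus with one side of order $N^{-2}$ and the
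other of order $N^{-1}$. Seen at the smaller scale, the manifold looks
like the quotient of $\R^4$ by a screw motion. This quotient is also the
geometry at infinity of the Ricci-flat Kerr and Chen--Teo instantons,
and there is room along the longer side for any given number of them.
Each Chen--Teo instanton adds one to the signature, and adds almost
nothing to the volume.

Two facts make it possible to correct the resulting metric to an
Einstein metric. First, if the angle of the screw motion is an
irrational multiple of $2\pi$, the only decaying infinitesimal
deformation of an instanton is its translation along the axis. This
reduces the problem to finding a critical point of a function of the
positions of the instantons. Second, this function is to leading order
a sum of reciprocal distances, so that on a circle it has a minimum away
from collisions.

Besides standard tools of analysis and topology, the proof uses the
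known properties of the instantons recalled in Example \ref{ex-known},
and the link complement recalled in Section \ref{sec-topology}.

\section{Instantons}

\begin{notation}
For a symmetric 2-tensor $h$ on a four-manifold, we put
\[
 \bar h=h-\tfrac12(\tr h)g,\qquad \beta h=-\operatorname{div}\bar h,
 \qquad Ph=\nabla^*\nabla h-2\mathring Rh,
\]
where the action of the curvature is normalized by $\mathring Rg=\Ric$.
Vector fields are identified with 1-forms, so that
$\beta\Lie_Vg=\nabla^*\nabla V-\Ric(V)$. We write $(\cdot,\cdot)$ for
the $L^2$ product, $\Delta$ for $\tr\Hess$, and $*$ for an unspecified
contraction. In this section, the estimate $u=O(r^{-\gamma})$ includes
the bounds $|\nabla^lu|\le C_lr^{-\gamma-l}$ for all $l$.
\end{notation}

\subsection{Asymptotically flat ends}

On $\R^3\times\R$ we use coordinates $(x,t)$, with $x=(x_1,x_2,z)$ and
$r=|x|$, and the metric $g_0=dx^2+dt^2$. Let $E_{T,\theta}$ be the
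quotient by the screw motion which rotates $x$ through the angle
$\theta$ about the $z$-axis and adds $T>0$ to $t$. The field
$\partial_t$ and the rotation field $\partial_\varphi$ generate an
action of a two-torus $\T$ on $E_{T,\theta}$. If $\theta/2\pi$ is
irrational, the flow of $\partial_t$ is dense in $\T$.

\begin{dfn}\label{df-instanton}
An {\bf admissible instanton} is a complete, simply connected,
Ricci-flat four-manifold $(Y,g_Y)$ with the following properties.
\begin{enumerate}
\item The torus $\T$ acts by isometries, and the orbit space is a closed
half-plane. The action is free over the interior. A finite nonempty set
of fixed points divides the boundary into {\bf rods}, over each of which
the isotropy group is a circle.
\item Outside a compact set, $Y$ is equivariantly diffeomorphic to the
end of some $E_{T,\theta}$, and $g_Y-g_0=O(r^{-1})$.
\item For one of the orientations, the self-dual Weyl curvature $W^+$
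has eigenvalues $\alpha,-\alpha/2,-\alpha/2$, where $\alpha$ has no
zeros.
\item The number $\theta/2\pi\in(0,1)$ is irrational.
\end{enumerate}
\end{dfn}

We denote by $\widehat Y$ the closed manifold obtained by truncating the
end of $Y$ and attaching $S^1\times D^3$ equivariantly.

\begin{ex}\label{ex-known}
The Riemannian Kerr metrics \cite{GH} and the Chen--Teo metrics
\cite{ChenTeo} form two explicit two-parameter families of complete,
simply connected, Ricci-flat manifolds satisfying (1) and (2). They are
Hermitian and not K\"ahler, and they satisfy (3). For the Chen--Teo
metrics this is a theorem of Aksteiner and Andersson \cite{AA}; both
families are treated in \cite{BG}. In each family, $\theta$ is a
nonconstant continuous function of the parameters (see also \cite{LS}),
so each family has admissible members. There are two fixed points for
Kerr and three for Chen--Teo. Accordingly, $\widehat Y$ is $S^4$ in the
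first case and $\CP$ in the second \cite{ChenTeo,OR}.
\end{ex}

For the rest of this section, $(Y,g)$ is an admissible instanton.

\begin{lemma}\label{lem-mass}
The coordinates at infinity can be chosen so that
\begin{equation}\label{eq-mass}
  g-g_0=\frac{2m}{r}(dx^2-dt^2)+O(r^{-3/2}),\qquad m>0.
\end{equation}
\end{lemma}

\begin{proof}
The Laplacians of the coordinate functions are $O(r^{-2})$ and do not
depend on $t$. Adding equivariant, $t$-independent corrections of size
$O(r^{1/4})$, we make the coordinates harmonic near infinity. Then
$g-g_0=O(r^{-3/4})$, and Ricci-flatness shows that the Euclidean
Laplacian of $g-g_0$ on $\R^3$ is $O(r^{-7/2})$. Hence
$g-g_0=A/r+O(r^{-3/2})$ with $A$ constant. Harmonicity of the
coordinates gives $\bar A(x,\cdot)=0$ for all $x\in\R^3$. So $\bar A$ is
a multiple of $dt^2$, which gives the form \eqref{eq-mass}. Integrating
$\Delta|\partial_t|^2=2|\nabla\partial_t|^2$ over $Y$, we find $m>0$,
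because $\partial_t$ has a zero and therefore is not parallel.
\end{proof}

Comparison with the Schwarzschild metric now gives
$\alpha=2mr^{-3}+O(r^{-7/2})$. In particular, $\alpha$ is positive.

\subsection{Decaying deformations}

Extend $r$ to a positive function on $Y$. A tensor $u$ has {\bf finite
energy} if $\int(|\nabla u|^2+r^{-2}|u|^2)<\infty$. Compactly supported
tensors are dense in this space, and by Hardy's inequality on $\R^3$ the
first term controls the second. Balls of radius $r/2$ in the end have
volume comparable to $r^3$. Thus the local estimates recalled in the
Appendix show that a finite energy solution of $Ph=0$ is $O(r^{-1/2})$.

There is one obvious solution. Let $\zeta$ be an invariant vector field
equal to $\partial_z$ near infinity. Since
$\nabla^*\nabla\zeta=O(r^{-3})$, there is a unique field $\xi$ such that
$\nabla^*\nabla\xi=0$ and $\xi-\zeta$ has finite energy. It is
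invariant, and $\xi-\zeta=O(r^{-1/2})$. The tensor
\[
  h_Y=\Lie_\xi g
\]
has finite energy and satisfies $Ph_Y=0$. It is not zero, since
$h_Y(\partial_t,\partial_t)=\xi(|\partial_t|^2)=2mzr^{-3}+O(r^{-5/2})$.

We show in three steps that there are no other solutions. Throughout,
$h$ is a symmetric 2-tensor of finite energy with $Ph=0$.

\begin{lemma}\label{lem-decay}
We have $\tr h=0$, $\beta h=0$, and $h=O(r^{-3/2})$.
\end{lemma}

\begin{proof}
Both $\tr h$ and $\beta h$ are annihilated by $\nabla^*\nabla$ and tend
to zero. They vanish by the maximum principle.

On the end, the flat Laplacian of $h$ is $O(r^{-7/2})$. Consider the
flat bundle of symmetric tensors over a level set of $r$ in
$E_{T,\theta}$. Its rough Laplacian is diagonalized by products of a
constant tensor, a spherical harmonic of degree $l$, and a function
$e^{i\nu t}$, with eigenvalues $l(l+1)r^{-2}+\nu^2$. For $l=0$, the
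possible values of $\nu$ form a discrete set. So for large $r$ the
kernel consists of the parallel tensors, and all other eigenvalues are
at least $2r^{-2}$.

The component $a(r)$ of $h$ in the kernel satisfies
$a''+2a'/r=O(r^{-7/2})$, so $a=A/r+O(r^{-3/2})$. The root mean square
$F(r)$ of the remaining component tends to zero and satisfies, weakly,
\[
  F''+2r^{-1}F'-2r^{-2}F\ge -Cr^{-7/2}.
\]
Comparison with a multiple of $r^{-3/2}$ gives $F\le Cr^{-3/2}$. By the
local estimates, $h=A/r+O(r^{-3/2})$. As $h$ has zero divergence, $A$ is
a multiple of $dt^2$. As $h$ has zero trace, $A=0$.
\end{proof}

\subsection{The K\"ahler structure}

Put $g_s=g+sh$. A dot will denote the derivative in $s$ at $s=0$, and an
identity holds {\bf to first order} if it holds modulo $s^2$. By Lemma
\ref{lem-decay}, $g_s$ is Ricci-flat to first order. Any consequence of
such identities which is obtained by differentiation and algebraic
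operations again holds to first order.

Let $\alpha_s$ be the top eigenvalue of $W^+(g_s)$, which is simple, and
put
\[
  f_s=\alpha_s^{1/3},\qquad \hat g_s=f_s^2g_s.
\]
Let $\omega_s$ be a corresponding eigenform of $\hat g_s$-length
$\sqrt2$, and let $J_s$ be the associated almost complex structure. Set
$K_s=J_s\grad_{\hat g_s}f_s=-J_s\grad_{g_s}(1/f_s)$. Since
$\dot W^+=O(r^{-7/2})$ and $\alpha\sim2mr^{-3}$, we have, with respect
to $g$,
\begin{equation}\label{eq-variations}
  \dot f/f,\quad \dot J,\quad \dot K\ =\ O(r^{-1/2}).
\end{equation}

\begin{lemma}\label{lem-kahler}
To first order, $\hat g_s$ is K\"ahler with scalar curvature $6f_s$.
The field $K$ is a nonzero multiple of $\partial_t$, we have $\dot K=0$,
and $h$ is $\T$-invariant.
\end{lemma}

\begin{proof}
Let $\Psi=W^+(g_s)/\alpha_s$, so that $W^+(\hat g_s)=f_s\Psi$. By the
conformal covariance of the Bianchi identity, $\Psi$ has zero divergence
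with respect to $\hat g_s$, to first order. The resulting Weitzenb\"ock
formula \cite{Der,LeB} is
\begin{equation}\label{eq-weitz}
  \nabla^*\nabla\Psi+\tfrac12\Scal\,\Psi-6f\Psi^2+2f\tr(\Psi^2)I=0,
\end{equation}
where all operators refer to $\hat g_s$. Write
$\Psi=\frac32\Pi-\frac12I+\Psi_0$, where $\Pi$ is the projection onto
$\omega_s$ and $\Psi_0$ is a trace-free endomorphism of
$\omega_s^\perp$. If $\Psi_0=0$, the divergence of $\omega\otimes\omega$
vanishes, and its $\omega^\perp$-component says that $\nabla\omega=0$.
This applies at $s=0$ by hypothesis. On a K\"ahler surface the
eigenvalue of $W^+$ on $\omega$ is $\Scal/6$, so $\Scal=6f$.

Now take the trace-free part of the restriction of \eqref{eq-weitz} to
$\omega_s^\perp$. The contribution of $\nabla^*\nabla\Pi$ is quadratic
in $\nabla\omega_s$, and so is of order $s^2$. What remains is
\[
  \nabla^*\nabla\dot\Psi_0+9f\dot\Psi_0=0 .
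\]
Since $f>0$ and $|\dot\Psi_0|\le Cr^{-1/2}$, the maximum principle gives
$\dot\Psi_0=0$. The argument used at $s=0$ therefore applies to first
order.

Since $f_s^{-2}\hat g_s$ is Einstein to first order, the trace-free part
of $\Ric(\hat g_s)$ equals that of $-2f_s^{-1}\Hess f_s$. Thus
$\Hess f_s$ is $J_s$-invariant, and $K_s$ is a Killing field of
$\hat g_s$, to first order. It preserves $f_s$, so it is also a Killing
field of $g_s$. By \eqref{eq-mass}, $K$ is asymptotic to a nonzero
multiple of $\partial_t$. It equals that multiple, because a Killing
field of $g$ which tends to zero vanishes.

Differentiating $\Lie_{K_s}g_s=0$ gives $\Lie_Kh+\Lie_{\dot K}g=0$.
Applying $\beta$, we find $\nabla^*\nabla\dot K=0$, so $\dot K=0$ by
\eqref{eq-variations}. Hence $\Lie_Kh=0$, and the flow of $K$ is dense
in $\T$.
\end{proof}

\subsection{The moment map}

We recall the local description of toric K\"ahler surfaces
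\cite{Abreu,ACGT}. For a generator $X$ of the action, let
$d\mu^X=-\iota_X\omega$. Given a basis $X_1,X_2$ of generators, the
functions $\mu_i=\mu^{X_i}$ are local coordinates on the orbit space
$Q$, a manifold with corners. The smooth invariant functions are exactly
the smooth functions on $Q$. Put $H_{ij}=\hat g(X_i,X_j)$ and
$G=H^{-1}$. Over the interior of $Q$,
\begin{equation}\label{eq-toric}
 \hat g=\sum G_{ij}\,d\mu_i\,d\mu_j+\sum H_{ij}\,\vartheta_i\vartheta_j,
 \qquad \Scal=-\sum\partial_i\partial_jH_{ij},
\end{equation}
where the $\vartheta_i$ are closed connection forms and
$\partial_kG_{ij}$ is totally symmetric. On a rod whose isotropy circle
has generator $X$, of period $2\pi$, the function $\mu^X$ is constant.
With the appropriate sign of $X$, we have there
\begin{equation}\label{eq-boundary}
  H(X,\cdot)=0,\qquad dH(X,X)=2\,d\mu^X .
\end{equation}
By Lemma \ref{lem-kahler}, all of this applies to $\hat g_s$ to first
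order, and we may take $\mu_s^K=f_s$.

\begin{lemma}\label{lem-gauge}
Over the interior of $Q$, we have $h=\Lie_Vg$ for an invariant vector
field $V$.
\end{lemma}

\begin{proof}
We first show that the moment polygon does not move. The vanishing of
the scalar curvature of $f^{-2}\hat g$ reads
$6f^3+6f\Delta f-12|df|^2=0$. At a fixed point this becomes
\[
  f^2=-\Delta f=\tr(J\,\nabla K).
\]
There $\nabla K$ is the linearization of the fixed vector field $K$. It
commutes with $J$, while $\dot J$ anticommutes with $J$. So
$\tr(\dot J\,\nabla K)=0$, and $\dot f=0$ at every fixed point.

If two fixed points are joined by a rod with generator $X$, the
difference of the values of $\dot\mu$ at these points annihilates both
$X$ and $K$. These are independent, since $K$ is irrational. So
$\dot\mu$ has the same value at all fixed points, and we normalize this
value to be zero. Then $\dot\mu^X=0$ along every rod with generator $X$.

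Next we change gauge so that $\dot\mu=0$. Near a boundary point of $Q$,
choose a basis which contains the generators of the rods through that
point. Let $D$ be the diagonal matrix whose entries are the affine
defining functions of these rods, completed by $1$ if there is only one
rod. By \eqref{eq-boundary}, $H=D\widetilde H$ with $\widetilde H$
smooth and invertible. Hence
$G\dot\mu=\widetilde H^{-1}D^{-1}\dot\mu$ is smooth, and
\[
  Z=\sum G_{ij}\,\dot\mu_j\grad_{\hat g}\mu_i
\]
is a smooth invariant field with $Z\mu=\dot\mu$. Subtract $\Lie_Z$ from
all variations, and denote the new variations by primes. Then $\mu'=0$
and $f'=0$. By \eqref{eq-boundary}, both $H'(X,\cdot)$ and $dH'(X,X)$
vanish on each rod. So $D^{-1}H'D^{-1}$ is smooth, and so is
$G'=-GH'G$. As $Q$ is simply connected, $G'_{ij}=\partial_i\partial_jv$
for a smooth function $v$ on $Q$. Since $\Scal'=6f'=0$, we also have
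\begin{equation}\label{eq-abreu}
  \sum\partial_i\partial_jH'_{ij}=0.
\end{equation}

To control infinity, use the basis $K,\partial_\varphi$, with moment
coordinates $f,y$. The end of $Q$ is a rectangle $0<f<f_0$,
$y_-\le y\le y_+$. By \eqref{eq-variations}, $d\dot y=O(r^{-3/2})$.
Since $\dot y$ vanishes on the axis, $\dot y=O(r^{-1/2})$. Consider the
region $\delta\le f\le2\delta$, with the variable $t$ unwrapped. By
\eqref{eq-mass}, the metric $\hat g$, the generators
$K/\delta,\partial_\varphi$, and their moment coordinates $f/\delta,y$
converge smoothly as $\delta\to0$. The limit is a region in the product
of a hyperbolic plane and a round sphere. The variations of these data
are bounded by $C\delta^{1/2}$ in every $C^l$ norm. The constructions of
the last paragraph are local, so the same bound holds for $H'$ and $G'$
in the rescaled basis. In the original basis this says that
\[
 f^2|v_{ff}|+f|v_{fy}|+|v_{yy}|\le Cf^{1/2},\qquad
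 |H'_{11}|\le Cf^{5/2},\qquad |H'_{12}|\le Cf^{3/2}.
\]
Integrating in $f$, we get $|v_f|\le Cf^{-1/2}$ and $|v|+|v_y|\le C$.

Let $\phi$ be a cutoff function of $f/\delta$ which is $0$ for
$f\le\delta$ and $1$ for $f\ge2\delta$. Multiply \eqref{eq-abreu} by
$\phi v$ and integrate by parts twice. There are no boundary terms along
the rods, because $H'(X,\cdot)$ and $dH'(X,X)$ vanish there. The terms
containing derivatives of $\phi$ are bounded by $C\delta^{1/2}$, on a
set of area at most $C\delta$. Therefore
\[
  \int_Q\phi\,\tr(HG'HG')\,df\,dy\le C\delta^{3/2},
\]
and so $G'=0$ and $H'=0$.

In \eqref{eq-toric}, only the $\vartheta_i$ can now vary. Their
variations are closed basic forms $du_i$. The field $V=Z+\sum u_iX_i$
thus accounts for the variations of both $\hat g$ and $f$, and hence for
that of $g$.
\end{proof}

\begin{prop}\label{prop-kernel}
On an admissible instanton, every finite energy solution of $Ph=0$ is a
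multiple of $h_Y$.
\end{prop}

\begin{proof}
The field $V$ of Lemma \ref{lem-gauge} satisfies the prolonged equation
\[
  \nabla^2V=\Rm*V+g^{-1}*\nabla h .
\]
This is a linear system for $(V,\nabla V)$ with coefficients smooth on
$Y$. The set where $V$ is not yet defined is a finite union of surfaces.
Integrating along short paths which avoid them, we see that
$(V,\nabla V)$ is locally Lipschitz. So it extends to $Y$, and the
extension is smooth by the equation.

Since $\Rm=O(r^{-3})$ and $\nabla h=O(r^{-5/2})$, integration along rays
gives $|V|\le Cr$. It follows that $\nabla V$ tends at infinity to a
constant skew matrix. This matrix kills $\partial_t$ and commutes with
the rotations about the $z$-axis. After subtracting a multiple of
$\partial_\varphi$ from $V$, we may assume that it is zero. The equation
then gives in turn $|\nabla V|\le Cr^{-1}$, $|V|\le C\log r$, and
$|\nabla V|\le Cr^{-3/2}$. Hence $V$ tends to an invariant constant
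vector $a\partial_z+b\partial_t$. Finally,
$\nabla^*\nabla V=\beta h=0$, so the maximum principle gives
$V=a\xi+b\partial_t$.
\end{proof}

\section{Fillings}

Let $X$ be a connected, complete, oriented hyperbolic four-manifold of
finite volume, which has cusps, all with torus cross-sections. For each
cusp we fix a basis $e_1,e_2,e_3$ of its lattice $\Lambda\subset\R^3$,
an oriented admissible instanton $Y$, and an integer $k\ge1$. These data
may differ from one cusp to another, but we omit the index of the cusp.

\subsection{Long Dehn fillings}

Let $N$ be a large prime, the same for all cusps, and put
$n_2=\lfloor N\theta/2\pi\rfloor$. Choose an even integer
$n_1\in[0,2N)$ with $n_1n_2\equiv-1\pmod N$, and let
$n_3=(1+n_1n_2)/N$. Then
\[
  \sigma=Ne_1+n_1e_2,\qquad \tau=n_2e_1+n_3e_2
\]
is a basis of the lattice spanned by $e_1$ and $e_2$, and $|\sigma|$ is
comparable to $N$. Since $N\tau-n_2\sigma=e_2$, we have
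\begin{equation}\label{eq-lattice}
  \sigma\equiv e_1\pmod 2,\qquad
  \theta_N:=2\pi\langle\tau,\sigma\rangle/|\sigma|^2\longrightarrow\theta .
\end{equation}

Scale $\Lambda$ so that $\sigma$ has length $4\pi/3$. Choose Euclidean
coordinates $(u,t,z)$ so that $\sigma$ points along the $u$-axis and
$\tau$ lies in the half-plane $z=0$, $t>0$. The cusp is the region
$0<w\le w_N$, with $w_N$ comparable to $N$, of the metric
\begin{equation}\label{eq-blackhole}
  V^{-1}dw^2+V\,du^2+w^2(dt^2+dz^2)
\end{equation}
with $V=w^2$. Following \cite{And}, we replace $V$ by $w^2-w^{-1}$ for
$1\le w\le w_N/2$, and interpolate for $w_N/2\le w\le w_N$. The circle
$\sigma$ closes up smoothly at the {\bf core torus} $w=1$. Doing this in
all cusps gives a closed manifold $X_N$, whose volume tends to $\vol X$.
Its metric satisfies $\Ric=-3g$, except for an error of order $N^{-3}$
where we interpolated.

For $V=w^2-w^{-1}$, the curvature operator is diagonal in the coordinate
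frame. The planes $(w,u)$ and $(t,z)$ have curvature $-1+w^{-3}$, and
the other four have curvature $-1-\frac12w^{-3}$. So the eigenvalues of
$\mathring R$ are
\begin{equation}\label{eq-eigen}
  -3,\qquad 1-w^{-3},\qquad 1+\tfrac12w^{-3},\qquad 1+2w^{-3}.
\end{equation}
On the hyperbolic part, the same holds with $w^{-3}$ replaced by $0$.

We now multiply all lengths by $\eps^{-1}$, where $\eps=C_0N^{-2}$. We
call the new metric $g_N$, and put $\lambda=-3\eps^2$. We rescale $t$
and $z$ accordingly, and use normal coordinates $x_1,x_2$ on the
$(w,u)$-discs. With $\varrho^2=x_1^2+x_2^2$, we have
$g_N=g_0+O(\eps^2\varrho^2)$ on the {\bf tube} $\varrho\le\eps^{-1}$.
The element $\tau$ acts as a screw motion with angle $\theta_N$ and
period $T_N$ comparable to $C_0^{-1}$. The element $e_3$ acts by a
translation in $z$ of length $L$ comparable to $N$, composed with an
element of $\T$.

Passing to a subsequence, we assume that $T_N\to T>0$, and we scale $Y$
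so that its period is $T$. We fix $C_0$ so large that three things hold:
the coordinates of Lemma \ref{lem-mass} cover $r\ge1$; the tensor
$a=g_Y-g_0$ has norm at most $1/10$ there; and $h_Y$ does not vanish
identically on the remaining part of $Y$, which we call the {\bf body}.
We choose an invariant symmetric 2-tensor $\psi$, supported in the
interior of the body, with
\begin{equation}\label{eq-psi}
  (\psi,h_Y)=1 .
\end{equation}

\subsection{Inserting the instantons}

Let $R$ be a large number. A {\bf configuration} $\bz$ consists, for
each cusp, of $k$ points $z_j\in\R/L\mathbb Z$ whose mutual distances
$d_{ij}$ are at least $R$. Put $r_j=|x-(0,0,z_j)|$, measuring $z$ on the
circle.

\begin{notation}
From now on, statements hold for $R$ sufficiently large and for $N$
sufficiently large in terms of $R$. Constants do not depend on $R$, $N$,
or $\bz$. Sums over pairs $i,j$ involve only points in the same cusp.
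\end{notation}

Let $M$ be the manifold obtained from $X_N$ by replacing each set
$\{r_j<1\}$ with a copy of the body of $Y$. We choose the sign of the
coordinate $z$ so that the orientations agree.

Let $\eta_j$ be a fixed cutoff function of $r_j$, equal to $0$ for
$r_j\le2$ and to $1$ for $r_j\ge3$. Let $\chi_j$ be a fixed cutoff
function of $r_j/R^2$, equal to $1$ for $r_j\le R^2$ and to $0$ for
$r_j\ge2R^2$. Let $a_j$ be the translate of $a$ to $z_j$. Its lift is
invariant under rotations about the axis and under all translations in
$t$, so it makes sense on $E_{T_N,\theta_N}$. Outside the bodies, we put
\begin{equation}\label{eq-approx}
 g_\bz=g_0+(g_N-g_0)\prod_i\eta_i+\sum_j\chi_ja_j\prod_{i\ne j}\eta_i .
\end{equation}
This equals $g_N$ outside the union $U$ of the bodies and the sets
$\{r_j\le2R^2\}$, and we extend it by $g_N$. It equals $g_0+a_j$ for
$r_j\le2$. We identify $E_{T_N,\theta_N}$ with $E_{T,\theta}$ by the map
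which rotates $x$ through $(\theta-\theta_N)t/T_N$ and multiplies $t$ by
$T/T_N$. Then $g_0+a_j$ tends to $g_Y$ on compact sets as $N\to\infty$.
Interpolating between them in $1\le r_j\le2$, we obtain a metric $g_\bz$
on $M$ which is $g_Y$ on each body. Let $\psi_j$ be the copy of $\psi$
in the $j$th body.

Let $\rho$ be the minimum of $\eps^{-1}$ and the $r_j$. We set $\rho=1$
on the bodies and $\rho=\eps^{-1}$ outside the tubes. The curvature of
$g_\bz$ satisfies
\begin{equation}\label{eq-curv}
  |\nabla^l\Rm|\le C_l\,\rho^{-l}(\rho^{-3}+\eps^2).
\end{equation}
We use the norm $\|h\|_1^2=\int(|\nabla h|^2+\eps^2|h|^2)$ and its dual
norm $\|\cdot\|_{-1}$. We also use the weighted H\"older norms
$|\cdot|_{l;\gamma}$ of the Appendix, which control
$\rho^{\gamma+i}|\nabla^ih|$ for $i\le l$. Put
\[
  \|h\|_+=\|h\|_1+|h|_{2;1/8},\qquad
  \|f\|_-=\|f\|_{-1}+|f|_{0;2+1/8}.
\]
Lemma \ref{lem-hardy} gives the Hardy inequality
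\begin{equation}\label{eq-hardy}
  \int_U\rho^{-2}|h|^2+\int_M\rho^{-2-1/8}|h|^2\le C\|h\|_1^2 .
\end{equation}

\begin{lemma}\label{lem-error}
The error $e=\Ric(g_\bz)-\lambda g_\bz$ satisfies $\|e\|_-\le C/R$.
\end{lemma}

\begin{proof}
The interpolation in \eqref{eq-blackhole} contributes at most
$CN^{-3}\eps^{-1}\le C/N$. On $U$, the terms due to $g_N-g_0$, to
$\lambda$, and to the change of screw motion tend to zero as
$N\to\infty$ with $R$ fixed. Two kinds of terms remain. The interaction
of different tails $a_j$, including the effect of the $\eta_i$, is
bounded by $C\rho^{-3}\max(\rho,R)^{-1}$. The cutoff $\chi_j$
contributes at most $CR^{-6}$, on the shell $R^2\le r_j\le2R^2$. In both
cases each derivative gains a factor $\rho^{-1}$. These bounds give
$|e|_{0;2+1/8}\le C/R$ and $\int_U\rho^2|e|^2\le CR^{-2}$. Now apply
\eqref{eq-hardy}.
\end{proof}

\subsection{The reduced action}

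The solutions of $\Ric=\lambda g$ are the critical points of
$\calS(g)=\int(\Scal-2\lambda)\,dv_g$. For $g=g_\bz$, we introduce
\[
  \calF_\bz(h)=\calS(g+h)-\tfrac12(\beta h,\beta h),
\]
where $\beta$ and the inner product refer to $g$. Let $\calE(h)$ be
minus its gradient, so that
\begin{equation}\label{eq-gradient}
  (\calE(h),\gamma)=-d\calS_{g+h}(\gamma)+(\beta h,\beta\gamma).
\end{equation}
The variation formula for the Ricci tensor gives
\[
  \calE(h)=\bar e+\mathcal Ph+\mathcal Q(h),\qquad
  \mathcal Ph=\tfrac12\overline{Ph}+e*h .
\]
The operator $\mathcal P$ is elliptic and self-adjoint. The remainder
$\mathcal Q$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$,
$\Rm*h*h$, and $\lambda\,h*h$, with coefficients depending smoothly on
$h$. For $h,h'$ in a fixed small ball,
\begin{equation}\label{eq-quadratic}
  \|\mathcal Q(h)-\mathcal Q(h')\|_-
  \le C(\|h\|_++\|h'\|_+)\|h-h'\|_+ .
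\end{equation}
The H\"older part of this estimate is immediate. For the other part,
pair with a test tensor $\gamma$, integrate the second derivatives by
parts, and bound one factor in each term pointwise. For $h'=0$ this
gives
\[
 |(\mathcal Q(h),\gamma)|\le C\|h\|_+\int\Bigl(|\nabla h||\nabla\gamma|
  +\rho^{-1-1/8}|\nabla h||\gamma|+\rho^{-2-1/8}|h||\gamma|\Bigr),
\]
and \eqref{eq-hardy} applies. Differences are estimated in the same way.

\begin{prop}\label{prop-linear}
For every $f$ there is a unique pair $(h,c)$ with
\[
  \mathcal Ph=f+\sum_jc_j\psi_j,\qquad (h,\psi_j)=0\ \text{ for all }j.
\]
It satisfies $\|h\|_++|c|\le C\|f\|_-$.
\end{prop}

\begin{proof}
The problem has index zero, so it suffices to prove the estimate. We
first show that $\|h\|_1+|c|\le C\|f\|_{-1}$. If this fails, there is a
sequence with $R\to\infty$, with $N$ growing as fast as we wish, and
with $\|h\|_1+|c|=1$ and $\|f\|_{-1}\to0$.

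Around the $j$th body the metrics converge to $g_Y$. By
\eqref{eq-hardy}, a subsequence of the $h$ converges weakly to a tensor
$h_\infty$ of finite energy. It satisfies
$\frac12\overline{Ph_\infty}=(\lim c_j)\psi$ and $(h_\infty,\psi)=0$.
Pairing with $h_Y$ gives $\lim c_j=0$. Then $h_\infty=0$, by Proposition
\ref{prop-kernel} and \eqref{eq-psi}. Rellich's theorem and
\eqref{eq-hardy} now give
\begin{equation}\label{eq-nobubble}
  \int_U\rho^{-3}|h|^2\longrightarrow0 .
\end{equation}
By \eqref{eq-curv}, all curvature terms on $U$ are therefore negligible.

Pairing the equation with $\bar h$ gives
\begin{equation}\label{eq-form}
  \int\bigl(|\nabla h|^2-2\langle\mathring Rh,h\rangle\bigr)
  \longrightarrow0 .
\end{equation}
On any closed manifold, expanding
$\int|\nabla_kh_{ij}-\nabla_ih_{kj}|^2\ge0$ gives Koiso's inequality
\cite{Koiso}:
\[
  \int|\nabla h|^2\ge
  \int\langle\mathring Rh-\Ric\circ h,h\rangle .
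\]
Combining it with \eqref{eq-eigen}, \eqref{eq-nobubble}, and
\eqref{eq-form}, we find that
$\eps^2\int_{M\setminus U}(1-w^{-3})|h|^2\to0$. By Lemma
\ref{lem-hardy}(a), the measure $\eps^2|h|^2$ cannot concentrate at the
core tori. So $\eps^2\int_M|h|^2\to0$. Then \eqref{eq-form} gives
$\int|\nabla h|^2\to0$, which is a contradiction.

Lemma \ref{lem-hardy}(c) now bounds the local root mean square of $h$ by
$C\rho^{-1/8}\|f\|_{-1}$. The H\"older bound follows from the local
estimates of the Appendix.
\end{proof}

By Lemma \ref{lem-error}, Proposition \ref{prop-linear}, and
\eqref{eq-quadratic}, the contraction principle gives a unique small
solution $h_\bz$ of
\begin{equation}\label{eq-reduced}
  \calE(h_\bz)=\sum_jc_j\psi_j,\qquad (h_\bz,\psi_j)=0,
\end{equation}
and $\|h_\bz\|_+\le C/R$. It is smooth by elliptic regularity. We define
the {\bf reduced action} by
\[
  \Phi(\bz)=\calF_\bz(h_\bz).
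\]
Since $g_Y$ and $\psi$ are $\T$-invariant, $\Phi$ is a well-defined
function on the compact space of configurations. It is smooth by the
implicit function theorem. As $\|\calE(sh_\bz)\|_{-1}\le C/R$ for
$0\le s\le1$, we have
\begin{equation}\label{eq-phi}
  \Phi(\bz)=\calS(g_\bz)+O(R^{-2}).
\end{equation}

\begin{prop}\label{prop-critical}
If $\bz$ is an interior critical point of $\Phi$, then $g_\bz+h_\bz$ is
Einstein with constant $\lambda$.
\end{prop}

\begin{proof}
Write $g=g_\bz$, $h=h_\bz$, and $B=\beta h$. The action $\calS$ is
invariant under diffeomorphisms. So \eqref{eq-gradient} and
\eqref{eq-reduced} give, for every vector field $V$,
\[
  (B,\beta\Lie_V(g+h))=\sum_jc_j\,(\psi_j,\Lie_V(g+h)).
\]
By \eqref{eq-hardy}, the $L^2$ norm of $\Lie_Vh$ is at most
$CR^{-1}\|V\|_1$. Using also Lemma \ref{lem-error}, we obtain
\begin{equation}\label{eq-bianchi}
 (\nabla B,\nabla V)+3\eps^2(B,V)
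 =\sum_jc_j(\psi_j,\Lie_Vg)+O(R^{-1})(\|B\|_1+|c|)\|V\|_1 .
\end{equation}
Taking $V=B$ shows that $\|B\|_1\le C|c|$. It therefore suffices to
prove that $c=0$, for then $B=0$, and $d\calS_{g+h}=0$ by
\eqref{eq-gradient}.

To differentiate with respect to $z_j$, identify the manifolds for
nearby configurations by the flow of $(1-\eta_j)\partial_z$, extended by
the identity on the bodies. Let $\gamma_j$ be the resulting derivative
of $g_\bz$. By \eqref{eq-approx}, it is supported in $U$, it vanishes on
all the bodies, and
\begin{equation}\label{eq-gamma}
  |\gamma_j|\le Cr_j^{-2},\qquad
  \int_{r_j\ge b}\rho^2|\nabla\gamma_j|^2\le C/b\quad(b\ge1).
\end{equation}
As $R,N\to\infty$, it converges on compact subsets of the $j$th
instanton to $-\Lie_\zeta g_Y$, where $\zeta=\eta_j\partial_z$.

The constraints $(h,\psi_i)=0$ do not depend on $\bz$, so the derivative
of $h_\bz$ does not contribute to $\partial_j\Phi$. The derivative of
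the first term of $\calF_\bz$ is $d\calS_{g+h}(\gamma_j)$. This equals
$(B,\beta\gamma_j)$, because $(\psi_i,\gamma_j)=0$. The derivative of
the second term is bounded by
\[
  C\int|B|\bigl(|\gamma_j||\nabla h|+|\nabla\gamma_j||h|\bigr)
  \le CR^{-1}\|B\|_1 .
\]
At a critical point we thus have $|(B,\beta\gamma_j)|\le C|c|/R$ for
all $j$.

Suppose that $c\neq0$ along a sequence of critical points with
$R\to\infty$. Passing to a subsequence, we may assume that $c/|c|$ tends
to a unit vector $c^\infty$, and that $B/|c|$ tends weakly on the $j$th
instanton to a field $B_j$ of finite energy. By \eqref{eq-bianchi},
\[
  (\nabla B_j,\nabla V)=c_j^\infty(\psi,\Lie_Vg_Y)
\]
for compactly supported $V$, and hence for all $V$ of finite energy. The
bounds \eqref{eq-hardy} and \eqref{eq-gamma} allow us to pass to the
limit in $(B,\beta\gamma_j)/|c|$. Since $\zeta$ vanishes on the support
of $\psi$, we get
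\[
  0=(B_j,\nabla^*\nabla\zeta)=(\nabla B_j,\nabla(\zeta-\xi))
   =c_j^\infty(\psi,\Lie_{\zeta-\xi}g_Y)=-c_j^\infty .
\]
This holds for all $j$, which contradicts $|c^\infty|=1$.
\end{proof}

\subsection{The interaction of the instantons}

\begin{prop}\label{prop-newton}
There is a number $\Phi_0$, independent of $\bz$, such that
\[
  \Phi(\bz)=\Phi_0+\sum_{i<j}\frac{16\pi Tm^2}{d_{ij}}+O(R^{-3/2}),
\]
where $T$ and $m$ belong to the cusp containing $z_i$ and $z_j$.
\end{prop}

\begin{proof}
By \eqref{eq-phi}, it is enough to expand $\calS(g_\bz)-\calS(g_N)$,
which is an integral over $U$. Up to errors which tend to zero as
$N\to\infty$ with $R$ fixed, we may replace $g_N$ by $g_0$ and $\lambda$
by $0$, and work on $E_{T,\theta}$.

Let $v_j$ be the tensor $\chi_ja_j$, cut off in a fixed way in
$1\le r_j\le2$ and extended by zero to $r_j\le1$. Put
$u_i=\sum_{j\ne i}v_j$. Replacing each body by a flat piece changes the
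action by a constant. So we must expand $I(v)$, where
\[
  I(v)=\int\Scal(g_0+v)\,dv_{g_0+v},\qquad
  v=\sum_jv_j-\sum_i(1-\eta_i)u_i .
\]
After an integration by parts, the integrand of $I$ is a quadratic form
in $\partial v$ whose coefficients depend smoothly on $v$.

We first claim that
\begin{equation}\label{eq-taylor}
 I\Bigl(\sum_jv_j\Bigr)=\sum_iI(v_i)+\sum_iI'(v_i)u_i
   -\sum_{i<j}I''(0)(v_i,v_j)+O(R^{-2}\log R).
\end{equation}
Let $F(s_1,\dots,s_k)$ be the integrand evaluated on $\sum s_jv_j$. By
inclusion and exclusion, $F(1,\dots,1)$ is the sum of its one-body and
two-body terms, up to an error controlled by the derivatives
$\partial_i\partial_j\partial_lF$ with distinct indices. These are
bounded by $C\rho^{-3}\max(\rho,R)^{-2}$, whose integral is
$O(R^{-2}\log R)$. For two variables, since $F$ and $dF$ vanish at the
origin, Taylor's formula expresses
\[
 F(1,1)-F(1,0)-F(0,1)-\partial_2F(1,0)-\partial_1F(0,1)
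 +\partial_1\partial_2F(0,0)
\]
as an integral of $\partial_1^2\partial_2^2F$. This is bounded by
$C\rho^{-4}\max(\rho,R)^{-2}$, and \eqref{eq-taylor} follows.

The first variation $I'(v_i)$ is given by the Einstein tensor of
$g_0+v_i$. It is supported in $\{r_i\le2\}$, where $\eta_i=0$, and in
the shell $R^2\le r_i\le2R^2$, where it is of order $R^{-6}$. Hence
$I'(v_i)(\eta_iu_i)=O(R^{-2})$. On the other hand, $u_i$ is of order
$R^{-1}$ for $r_i\le3$, and so
\[
  I(v)=I\Bigl(\sum_jv_j\Bigr)
       -\sum_iI'(v_i)\bigl((1-\eta_i)u_i\bigr)+O(R^{-2}).
\]
The first variations thus cancel up to $O(R^{-2})$, and only the terms
$-I''(0)(v_i,v_j)$ depend on $\bz$.

By \eqref{eq-mass}, we may replace $v_i$ in these terms by
$2\phi_i(dx^2-dt^2)$, where $\phi_i=m/r_i$. The error is bounded by
multiples of the integrals
\[
 \int_{\R^3}r_i^{-5/2}r_j^{-2}\le CR^{-3/2},\qquad
 \int_{r_i\ge R^2}r_i^{-2}r_j^{-2}\le CR^{-2}.
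\]
For a function $\phi$ on $\R^3$, the action density of
$e^{2\phi}dx^2+e^{-2\phi}dt^2$ is $-2|d\phi|^2$, up to a divergence.
Therefore
\[
  -I''(0)(v_i,v_j)
  =4T\int_{\R^3}\langle d\phi_i,d\phi_j\rangle+O(R^{-3/2})
  =\frac{16\pi Tm^2}{d_{ij}}+O(R^{-3/2}).\qedhere
\]
\end{proof}

On the boundary of the space of configurations, some $d_{ij}$ equals
$R$, so $\Phi-\Phi_0$ is at least a fixed positive multiple of $R^{-1}$.
When the points are equally spaced, the $d_{ij}$ are comparable to $N$,
and $\Phi-\Phi_0\le CR^{-3/2}$. Hence $\Phi$ attains its minimum in the
interior, and Proposition \ref{prop-critical} applies. (If $k=1$ in all
cusps, there is no boundary.) Since $|h_\bz|\le C/R$, the volume of
$\eps^2(g_\bz+h_\bz)$ is as close to $\vol X$ as we wish. We have proved
the following.

\begin{thm}\label{thm-gluing}
Let $X$, the bases of its cusp lattices, the instantons, and their
numbers be as above, and let $\delta>0$. For infinitely many $N$, the
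manifold $M$ obtained by inserting the instantons in $X_N$ carries a
metric $g$ with $\Ric=-3g$ and $|\vol(M,g)-\vol X|<\delta$.
\end{thm}

\subsection{The diffeomorphism type}\label{sec-topology}

Ivan\v si\'c \cite{Iv1,Iv2} showed that the standard smooth $S^4$
contains five disjoint tori whose complement $X$ has a complete
hyperbolic metric of finite volume. The cusp sections are three-tori.
Since $\chi(X)=2$, the volume is $8\pi^2/3$. We use this manifold, and
in each cusp we take $e_1$ to be the meridian.

\begin{lemma}\label{lem-topology}
If $Y_1,\dots,Y_q$ is the list of all the inserted instantons, then $M$
is diffeomorphic to the connected sum of
$\widehat Y_1,\dots,\widehat Y_q$ and $q$ sphere bundles over $S^2$.
\end{lemma}

\begin{proof}
The body of $Y_j$ is the complement of a tubular neighborhood of a
circle in the simply connected manifold $\widehat Y_j$. Such a circle is
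isotopic to a trivial one, so the body is
$(D^2\times S^2)\#\widehat Y_j$. By Gluck's description of the
diffeomorphisms of $S^1\times S^2$ \cite{Gluck}, inserting the body
amounts to surgery on a circle, with one of its two framings, followed
by connected sum with $\widehat Y_j$.

Consider the first surgery in a given cusp. The cusp section is a
principal bundle over a circle, whose group is the two-torus with
lattice $\mathbb Ze_1+\mathbb Ze_2$. For any basis $(\sigma,\tau)$ of
this lattice, define a filling $W(\sigma,\tau)$ as follows. Take a
collar of the cusp section, divide the base circle at its inner end into
two arcs, and collapse the circle $\sigma$ over one arc and the circle
$\tau$ over the other. This is the Dehn filling along $\sigma$, followed
by surgery on an orbit in the core torus, with the framing given by the
action of the circle $\tau$. The other framing gives
$W(\sigma,\tau+\sigma)$.

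Since $\pi_1SO(3)=\mathbb Z/2$, replacing $\tau$ by $\tau\pm2\sigma$
does not change $W(\sigma,\tau)$ relative to its boundary. The
definition is symmetric, so neither does replacing $\sigma$ by
$\sigma\pm2\tau$ (compare \cite{Mon}). For either framing,
\eqref{eq-lattice} shows that $e_1$ has an odd first coordinate and an
even second coordinate in the relevant basis. By the Euclidean
algorithm, these moves lead to a basis whose first vector is $\pm e_1$.
So our filling is also the result of a surgery on a circle in the
filling along the meridian.

Hence, apart from the summands $\widehat Y_j$, the manifold $M$ is
obtained from $S^4$ by $q$ successive surgeries on circles. In a simply
connected four-manifold, each such surgery adds a connected summand
which is an $S^2$-bundle over $S^2$.
\end{proof}

Suppose now that $5\le q<p\le2q$. Take $p-q$ Chen--Teo instantons,
oriented so that $\widehat Y=\CP$, and $2q-p$ Kerr instantons. There are
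$q\ge5$ instantons in all, so we can distribute them among the five
cusps in such a way that each cusp receives at least one, and only one
kind. The $S^2$-bundles over $S^2$ are $S^2\times S^2$ and $\CP\#\CPb$,
and they become diffeomorphic after connected sum with $\CP$. Since
$p>q$, Lemma \ref{lem-topology} shows that $M$ is diffeomorphic to
$M_{p,q}$. Theorem \ref{thm-gluing} now gives our main result.

\begin{thm}\label{thm-main}
Let $5\le q<p\le2q$ and $\delta>0$. Then $p\,\CP\#q\,\CPb$, with its
standard smooth structure, carries a metric $g$ with
\[
  \Ric(g)=-3g,\qquad |\vol(g)-8\pi^2/3|<\delta .
\]
In particular, closed simply connected Einstein four-manifolds with
$\Ric=-3g$ and volume less than $27$ realize every nonzero signature,
and their Euler characteristics are unbounded.
\end{thm}

\section{Discussion: the remaining range}

The slope $2$ in Theorem \ref{thm-main} comes from the Chen--Teo
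instanton, which adds $3$ to the Euler characteristic and $1$ to the
signature. We prove nothing about the range $2q<p\le5q+4$, which the
Hitchin--Thorpe inequality also allows. To enter it by this method, one
would need an asymptotically flat instanton with a larger ratio of
signature to Euler characteristic for which Proposition
\ref{prop-kernel} holds. The lower bound $q\ge5$ is just the number of
cusps of the link complement.

All of our metrics keep a hyperbolic part of fixed size. The
construction therefore does not decide whether the volumes of closed
four-manifolds with $\Ric=-3g$ have a positive lower bound.

\section{Some history}\label{sec-history}

Apart from the Fubini--Study metric, the classical Einstein metrics on
the manifolds $M_{p,q}$ are those of Page \cite{Page} on $M_{1,1}$, of
Chen, LeBrun, and Weber \cite{CLW} on $M_{2,1}$, and the
K\"ahler--Einstein metrics on $M_{p,1}$ for $3\le p\le8$ \cite{Tian}.
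The theorem of Aubin and Yau gives negative Einstein metrics on many
complex surfaces which are homeomorphic to some $M_{p,q}$, but their
smooth structures are exotic. We know of no published construction of an
Einstein metric on a manifold covered by Theorem \ref{thm-main}.

Einstein Dehn filling with the metric \eqref{eq-blackhole} is due to
Anderson \cite{And}; see also Bamler \cite{Bam}. These fillings keep the
Euler characteristic of the hyperbolic manifold and have signature zero.
The use of an $L^2$ estimate together with pointwise estimates, in
gluing problems for negative Einstein metrics, appears in the work of
Fine and Premoselli \cite{FP} and of Hamenst\"adt and J\"ackel
\cite{HJ}.

Instantons with cubic volume growth were glued along short circles, in
the hyperk\"ahler setting, by Foscolo \cite{Fos}. Without special
holonomy one meets obstructions, which were studied for Eguchi--Hanson
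bubbles by Biquard \cite{Biq} and by Brendle and Kapouleas \cite{BK}.
Our reduction to finitely many parameters follows the method of Floer
and Weinstein \cite{FW}. The configuration itself has two precedents in
physics. Periodic chains of Schwarzschild black holes were found by
Myers \cite{Myers} and by Korotkin and Nicolai \cite{KN}. Black holes
localized at the tip of metrics like \eqref{eq-blackhole} were proposed
by Aharony, Minwalla, and Wiseman \cite{AMW}.

Proposition \ref{prop-kernel} is a version, with the decay conditions
which we need, of known rigidity properties of Hermitian instantons. The
conformal K\"ahler structure comes from Derdzi\'nski \cite{Der}. The use
of \eqref{eq-weitz} to detect it goes back to Wu \cite{Wu} and LeBrun
\cite{LeB}, and was carried over to instantons by Biquard, Gauduchon,
and LeBrun \cite{BGL}. The vanishing of $\dot\Psi_0$ is the mode
stability of Andersson, Araneda, and Dahl \cite{AAD}, and infinitesimal
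rigidity is treated by Andersson and Araneda \cite{AnAr}. The
integration by parts in Lemma \ref{lem-gauge} is the linearization of
Guan's uniqueness argument for extremal toric metrics \cite{Guan}.

\appendix
\section{Estimates on collapsed manifolds}

Our metrics have small injectivity radius, so we describe the local
estimates which we use. Suppose that $|\nabla^l\Rm|\le C_l\rho^{-2-l}$,
and that $\rho$ varies by a bounded factor on each ball $B_x$ of radius
$\kappa\rho(x)$, for a small fixed $\kappa$. This holds on $M$, and on
$Y$ with $\rho=r$. Pull the metric back by $\exp_x$ and rescale it by
$\rho(x)^{-2}$. The result is a ball of uniformly bounded geometry. We
define $|h|_{l;\gamma}$ to be the supremum over $x$ of $\rho(x)^\gamma$
times the $C^{l,1/2}$ norm, on this ball, of the components of $h$ in a
radially parallel orthonormal frame of the original metric. The interior
Schauder estimates hold uniformly on these balls.

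The mean value inequality requires only a lower bound on the Ricci
curvature \cite{SC}. It says that, if $u\ge0$ and
$\Delta u\ge-C\rho^{-2}u-F$ on $B_x$ for a constant $F\ge0$, then
\[
  u(x)\le C\Bigl(\frac1{\vol B_x}\int_{B_x}u^2\Bigr)^{1/2}+C\rho(x)^2F .
\]
By Kato's inequality, it applies to the norm of a tensor $h$ in terms of
a bound for $Ph$ or $\nabla^*\nabla h$. These two facts are the local
estimates used in the text. The following lemma also applies to tensors,
by taking norms.

\begin{lemma}\label{lem-hardy}
Let $u$ be a function on $(M,g_\bz)$ with $\|u\|_1\le1$. Then:
\begin{enumerate}
\item[(a)] $\eps^2\int_{\eps\varrho\le\delta}u^2\le C\delta$ for
$0<\delta<1$, the integral being taken outside the bodies;
\item[(b)] $\int_{\rho\le\sqrt N}\rho^{-2}u^2
+\int_M\rho^{-2-1/8}u^2\le C$;
\item[(c)] the mean of $u^2$ over $B_x$ is at most $C\rho(x)^{-1/4}$.
\end{enumerate}
\end{lemma}

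\begin{proof}
Outside the bodies, $g_\bz$ is uniformly equivalent to $g_N$. On the
tubes, $g_N$ is uniformly equivalent to $g_0$. Using the Poincar\'e
inequality on the shells $1\le r_j\le2$, extend $u$ from the complement
of the bodies to a function on $X_N$ of bounded norm. By the Poincar\'e
inequality again, the integral of $u^2$ over a body is controlled by the
gradient and by the integral over the adjacent shell. So it suffices to
work on $X_N$.

On the unit disc in the plane, we have
\[
  \int\frac{u^2}{|y|^2\log^2(3/|y|)}\le C\int(|\nabla u|^2+u^2).
\]
Apply this with $y=\eps(x_1,x_2)$ to the discs normal to a core torus,
and integrate over the torus. This gives (a). Since $\varrho\le\rho$ and
$\rho\ge1$, it also gives
\begin{equation}\label{eq-log}
  \int\rho^{-2}u^2\le C\log^2N .
\end{equation}

On each ray in $\R^3$ issuing from $(0,0,z_j)$, subtract from $u$ its
mean over $L/4\le r\le L/2$ and apply the one-dimensional Hardy
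inequality. This gives
\[
 \int_0^{\sqrt N}u^2\,dr\le C\int_0^{L/2}(\partial_ru)^2r^2\,dr
   +\frac{C\sqrt N}{L^3}\int_{L/4}^{L/2}u^2r^2\,dr .
\]
Integrate over all the rays and over $t$. By \eqref{eq-log}, the last
term contributes at most $CN^{-1/2}\log^2N$. This bounds the first
integral in (b). The second is bounded by the first and by
\eqref{eq-log}, since $\rho^{-1/8}\log^2N\le C$ where $\rho\ge\sqrt N$.

Finally, $\vol B_x\ge C^{-1}\rho^2\min(\rho,N)$. In a tube this is clear
from the flat model. Outside the tubes it holds because, before
rescaling, the level tori of $w$ have bounded diameter and volume at
least $C^{-1}N^{-3}$. So the mean in (c) is at most $C\rho^{-1}$ if
$\rho\le\sqrt N$ on $B_x$, and at most $C\log^2N/\min(\rho,N)$
otherwise. Since $\rho\le N^2$, both bounds imply (c).
\end{proof}

\end{document}
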